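# Donaldson Wall-Crossing Formulas Via Surgery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the wall-crossing formula for the Donaldson invariants of every smooth closed four-manifold with $b^+=1$. There is no condition on the fundamental group or on the number of singular points of the reducible. The answer is the formula predicted by Mariño and Moore. For $b_1=0$ it is Göttsche's formula, and it implies the Kotschick–Morgan conjecture. We also show that the period map of any closed four-manifold is onto, and is a weak homotopy equivalence over every open set.

## 0: Definitions and Notation

Four-manifolds are smooth, connected and oriented. They are closed unless they occur as pieces of a decomposition. We identify $H^2$ with $H_2$ by Poincaré duality. Let $x\in H_0(X)$ be the class of a point, and let
$$\mathbb A(X)=\operatorname{Sym}(H_0\oplus H_2)\otimes\Lambda(H_1),$$
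with rational coefficients and with $H_i$ in degree $4-i$.

Given $w\in H^2(X;\mathbb Z)$ and $p\equiv w^2 \pmod 4$, take the $U(2)$ bundle with $c_1=w$ whose adjoint bundle has $p_1=p$. The projectively anti-self-dual connections with fixed determinant, modulo gauge transformations of determinant one, form a moduli space of dimension
$$d(p)=-2p-3(1-b_1+b^+).$$
It is oriented by $w$ together with orientations of $H^1$ and $H^+$. Replacing $w$ by $w-2\ell$ multiplies the orientation by $(-1)^{\ell^2}$ [D1]. For $z\in\mathbb A(X)$ of degree $d(p)$, the Donaldson invariant $D^w(z)$ evaluates $\mu(z)$ on this space, where $\mu$ is slant product with $-\frac14p_1$ of the universal bundle. We follow [KM1]. In particular, flat connections are removed as in [MM], by defining $D^w_X(z)$ to be $D^{w+E}_{X\#\overline{\mathbb{CP}}^2}(Ez)$, where $E$ is the exceptional class.

Suppose $b^+(X)=1$, and orient $H^+$ by choosing a component of the positive cone. A metric has a period point $\omega$ in this component. A class $\alpha=w-2\ell$ with $p\le\alpha^2<0$ defines a *wall* $\alpha^\perp$, and the components of the complement of the walls are the *chambers*. When $\omega$ lies on the wall there is a reducible with $r=(\alpha^2-p)/4$ singular points, and the invariant can jump. Kotschick and Morgan [KoM] conjectured that, for simply connected $X$, the jump is a polynomial in $\alpha$ and the intersection form, with coefficients depending only on $\alpha^2$, $p$ and the homotopy type of $X$.

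The case $r=0$ is treated in [Ko]. Leness [L] computed the jump for simply connected $X$ and $r\le2$. He also pointed out a difficulty in the argument of [KoM] that the invariants depend only on the chamber. Assuming the conjecture, Göttsche [G] expressed all the jumps in terms of modular forms. Building on [EG] and [FQ], Göttsche, Nakajima and Yoshioka [GNY] proved his formula for simply connected projective surfaces, using [Moc] for walls which are not good. A proof of the conjecture for simply connected manifolds is given in Chen's preprint [C]. Feehan and Leness [FL] treat $b_1=0$ by the methods of their work on $SO(3)$ monopoles, which rest on a hypothesis about local gluing maps. Other announced proofs are mentioned in [G] and [GNY].

For $b_1>0$, Muñoz [Mu] expressed the jump as an integral over Hilbert schemes when $X$ is a projective surface with $-K$ effective, and evaluated it for $r\le1$. Mariño and Moore [MaM], extending [MW], derived a formula for all $r$ from physical arguments. We prove this formula for all smooth $X$, allowing torsion in homology and an arbitrary fundamental group.

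Put
$$\theta=\sum_{n\in\mathbb Z}(-1)^nq^{n^2},\qquad \theta_2=\sum_{n\in\mathbb Z}q^{(n+1/2)^2},\qquad \theta_3=\sum_{n\in\mathbb Z}q^{n^2},$$
$$f=\tfrac12\theta_2\theta_3,\qquad u=\frac{\theta_2^2}{\theta_3^2}+\frac{\theta_3^2}{\theta_2^2}.$$
A prime denotes $q\,d/dq$. Let $J=H^1(X;\mathbb R)/H^1(X;\mathbb Z)$, and let $\mathcal E\in H^1(X)\otimes H^1(J)$ be the first Chern class of the Poincaré bundle. For $\gamma\in H_1(X)$ and $S\in H_2(X)$ put $\nu(\gamma)=\mathcal E/\gamma$ and $\nu(S)=\mathcal E^2/S$. With $\sigma$ the signature of $X$, define a linear function $\Phi_\alpha$ on $\mathbb A(X)$ by
$$
\begin{aligned}
\Phi_\alpha(\gamma_1\cdots\gamma_k\,e^{S+yx})=\operatorname*{Coeff}_{q^0}\Bigg[\,&q^{-\alpha^2/4}\,\theta^{\sigma+8}f^{\,b_1-3-k}\exp\Big(\frac{\alpha\cdot S}{2f}+\frac{\theta'S^2}{2\theta f^2}-yu\Big)\\
&\times\int_J\nu(\gamma_1)\cdots\nu(\gamma_k)\exp\Big(-\frac{4f}{\theta^8}\nu(\alpha)-\frac{4f'}{f\theta^8}\nu(S)\Big)\Bigg].
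\end{aligned}\tag{0.1}
$$
In degree $d(p)$ the bracket is $q^{(p-\alpha^2)/4}$ times a power series in $q$, so $\Phi_\alpha$ vanishes there if $\alpha^2<p$.

The torus $J$ is oriented by the orientation of $H^1$, up to a sign depending only on $b_1$. This sign reflects ordering conventions and we do not make it explicit. It is $+1$ when $b_1=0$.

**Theorem 0.1.** *Let $X$ be any closed four-manifold with $b^+=1$, and let $z\in\mathbb A(X)$ have degree $d(p)$. Then $D^w(z)$ depends on the metric only through the chamber of its period point. For $\omega_\pm$ in any two chambers,*
$$D^w_{\omega_+}(z)-D^w_{\omega_-}(z)=\sum_\ell(-1)^{\ell^2+\alpha^2+1}\,\Phi_\alpha(z).$$
*The sum is over the $\ell\in H^2(X;\mathbb Z)$ for which $\alpha=w-2\ell$ satisfies $\alpha\cdot\omega_-<0<\alpha\cdot\omega_+$.*

When $b_1=0$, formula (0.1) is a polynomial in $\alpha\cdot S$ and $S^2$ whose coefficients depend only on $\alpha^2$, $\sigma$ and the degrees. This is the Kotschick–Morgan conjecture. The observables which [MaM] attach to three-cycles are not part of $\mathbb A(X)$ and are not considered here.

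We never describe a neighborhood of a reducible with singular points. Instead we define a difference term for every $b^+$, using families of metrics, and follow it through surgeries. The only gluing theorems needed are the elementary blow-up formula and gluing along $S^1\times S^2$ in the absence of bubbling.

Section 1 studies the period map and defines the difference term. Section 2 proves two surgery formulas. In Section 3 we show that the difference term is determined by cohomological data (3.1), evaluate it on ruled surfaces (3.2), build enough examples from these by surgery (3.3), and prove Theorem 0.1 (3.4).

## 1: The Period Map and Linking Spheres

Let $Y$ be any four-manifold, and let $\operatorname{Gr}(Y)$ be the space of maximal positive subspaces of $H^2(Y;\mathbb R)$. The period map $\Pi$ sends a metric to its space of self-dual harmonic forms. Given $H\in\operatorname{Gr}(Y)$, write $a=a^++a^-$ for the splitting of a class along $H\oplus H^\perp$, and put $|a^\pm|^2=\pm(a^\pm)^2$. If $H=\Pi(g)$, then $|a^\pm|$ is the least value of $\|\eta^\pm\|_{L^2(g)}$ among closed forms $\eta$ representing $a$.

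**Lemma 1.1.** *Let $K\subset Y$ be a compact submanifold of codimension at least two, and let $a\in H^2(Y;\mathbb R)$ restrict to zero on $K$. The harmonic representative of $a$ is an $L^2$ limit of closed representatives, each vanishing near $K$.*

*Proof.* Write the harmonic form as $d\lambda$ on a tubular neighborhood of $K$. Let $\chi$ equal one within distance $s^2$ of $K$, vanish beyond distance $s$, and interpolate logarithmically, after smoothing. Then $\|d\chi\|_{L^2}^2=O(1/|\log s|)$. So $d(\chi\lambda)\to0$ in $L^2$ as $s\to0$, and we subtract this form. ∎

**Theorem 1.2.** *For every open set $\Omega\subset\operatorname{Gr}(Y)$, the map $\Pi^{-1}(\Omega)\to\Omega$ is a weak homotopy equivalence. Moreover $\Pi$ is onto.*

Surjectivity was conjectured by Katz. Scaduto [S2] proved it for $b^+=1$ and showed in general that the image is dense. We use disjoint surfaces as he does.

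*Proof.* We may assume $b^\pm>0$. Fix $H$, with orthonormal bases $a_i$ of $H$ and $n_j$ of $H^\perp$. For $H'\in\operatorname{Gr}(Y)$ put
$$\rho_H(H')=\sum_i|a_i^-|^2=\sum_j|n_j^+|^2,$$
where the splittings are those of $H'$. If $H'$ is the graph of a map $H\to H^\perp$ with singular values $\lambda_k$, both sums equal $\sum\lambda_k^2/(1-\lambda_k^2)$. So the sets $B=\{\rho_H<c\}$ are contractible. Those with $H$ rational form a basis of the topology. By McCord's theorem [Mc, Theorem 6], a map which is a weak equivalence over each member of a basis is a weak equivalence. It therefore suffices to show that each such $\Pi^{-1}(B)$ is weakly contractible.

Represent an orthogonal integral basis of $H^\perp$ by connected surfaces $\Sigma_j$, made disjoint by adding tubes. Let $g_s$ be a compact family of metrics in $\Pi^{-1}(B)$. By Lemma 1.1, for each $s$ the $a_i$ have representatives $\eta_i$ vanishing near the $\Sigma_j$ with $\sum\|\eta_i^-\|^2_{g_s}<c$. This inequality is open in $s$. By compactness there is a neighborhood $U$ of $\bigcup\Sigma_j$ with the following property.

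(a) Any metric agreeing with some $g_s$ outside $U$ lies in $\Pi^{-1}(B)$.

Choose Thom forms $\varphi_j=d(h\vartheta_j)$ with disjoint supports in $U$. Here $\vartheta_j$ is a connection form of nowhere zero curvature on the normal circle bundle, and $h$ is a monotone function of the radius. The form $\varphi_j\wedge\varphi_j=2h\,dh\wedge\vartheta_j\wedge d\vartheta_j$ does not change sign, and its integral is $\Sigma_j^2<0$. So $\varphi=\sum\varphi_j$ satisfies $\varphi\wedge\varphi\le0$.

Regard $\varphi$ as a skew endomorphism by means of a metric $g$, and put $g^\epsilon=g((\epsilon^2-\varphi^2)^{1/2}\cdot,\cdot)$. At any point there is an oriented orthonormal coframe in which $\varphi=\lambda_1e^{12}+\lambda_2e^{34}$, with $\lambda_1\lambda_2\le0$. Writing $\mu_i=(\epsilon^2+\lambda_i^2)^{1/2}$, we find
$$\|\varphi^+\|^2_{g^\epsilon}=\tfrac12\int_Y\Big(\frac{\lambda_1}{\mu_1}+\frac{\lambda_2}{\mu_2}\Big)^2\mu_1\mu_2\,d\mathrm{vol}_g.$$
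This tends to zero with $\epsilon$, by dominated convergence. For small $\epsilon$, the second expression for $\rho_H$ now gives a second property.

(b) Any metric agreeing with $g^\epsilon$ on the support of $\varphi$ lies in $\Pi^{-1}(B)$.

In particular $\Pi^{-1}(B)$ is not empty. Take a cut-off function $\chi$ supported in $U$ and equal to one on the support of $\varphi$. Deform $g_s$ linearly to $(1-\chi)g_s+\chi g^\epsilon$, and then linearly to $g^\epsilon$. The first deformation stays in $\Pi^{-1}(B)$ by (a), and the second by (b). This contracts the family.

Finally, $\operatorname{Gr}(Y)$ is an open cell. If $\Pi$ missed a point, the contractible space of all metrics would be weakly equivalent to the complement of that point, which is homotopy equivalent to a sphere. ∎

From now on suppose that $b=b^+(Y)\ge1$, and that $w$ is odd on an embedded sphere $E_0$ of square $-1$. Then there are no flat connections. Let $\mathcal L(Y)$ be the set of real classes $\beta$ in the image of $w+2H^2(Y;\mathbb Z)$ with $\beta^2\ge p$. The nonempty sets
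$$W^\beta=\{H:\beta^+=0\},\qquad \beta\in\mathcal L(Y),$$
form a locally finite family of connected submanifolds of codimension $b$ in $\operatorname{Gr}(Y)$. Let $\Omega(Y)$ be their complement. We co-orient $W^\beta$ by $H\mapsto\beta^+\in H$.

Let $B$ be a closed oriented manifold parametrizing metrics with periods in $\Omega(Y)$, and let $z$ have degree $d(p)+\dim B$. Write $\langle z,B\rangle$ for the signed count of the parametrized moduli space, cut down by geometric representatives of $z$. This is the usual construction of [DK, §9.2] and [KM1, §2], in families as in [R] and [KM2], with small holonomy perturbations [Kr] for transversality.

There are no reducibles in any stratum. A bubble lowers the dimension by eight and releases constraints of total degree at most four, so cut-down spaces of dimension at most three are compact. Hence $\langle z,B\rangle$ is invariant under bordism in $\Pi^{-1}(\Omega(Y))$. By Theorem 1.2 it is defined for every map $B\to\Omega(Y)$ and depends only on the bordism class of that map. For $b=1$ this says that the invariants depend only on the chamber.

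Call $(\alpha,r)$ *admissible* if $\alpha\in H^2(Y;\mathbb Z)$, $0\le r<-\alpha^2$, and $\alpha\cdot E_0=-1$ for some oriented sphere $E_0$ of square $-1$. Take $w=\alpha$ and $p=\alpha^2-4r$. Since $9\alpha^2<p$, the only multiples of $\alpha$ in $\mathcal L(Y)$ are $\pm\alpha$. Choose a small $b$-disc $\Delta$ which meets $W^\alpha$ once, positively, and meets no other wall. Define the *difference term*
$$\delta_Y(\alpha,r)(z)=\langle z,\partial\Delta\rangle,\qquad \deg z=d(p)+b-1.$$

If $b\ge2$, the other walls do not disconnect $W^\alpha$, so this is independent of $\Delta$. The same conclusion for $b=1$ will follow from Proposition 2.3. The orientation of $H^+$ enters twice and cancels. Thus $\delta_Y$ is invariant under diffeomorphisms preserving the orientations of $Y$ and of $H^1$.

Let $C\to\operatorname{Gr}(Y)$ be a map of a compact oriented $b$-manifold, taking $\partial C$ into $\Omega(Y)$ and meeting only walls of admissible classes. Removing small discs around the intersection points gives
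$$\langle z,\partial C\rangle=\sum_\beta(-1)^{((w-\beta)/2)^2}\,(C\cdot W^\beta)\;\delta_Y\big(\beta,\tfrac14(\beta^2-p)\big)(z),\tag{1.1}$$
where one class $\beta\in w+2H^2(Y;\mathbb Z)$ is chosen for each wall.

## 2: Surgery on Circles

Let $\gamma\subset Y\setminus E_0$ be a framed circle, and let $Y^\circ$ be the complement of its neighborhood. We fill in the boundary $S^1\times S^2$ in three ways:
$$N_0=S^1\times D^3,\qquad N_1=D^2\times S^2,\qquad N_2=N_1\#\overline{\mathbb{CP}}^2.$$
The results are $Y$, the surgered manifold $Y_\gamma$, and $Z=Y_\gamma\#\overline{\mathbb{CP}}^2$. A trivialization of the determinant bundle near $\gamma$ determines an extension $\tilde w$ of $w|_{Y^\circ}$ to $Y_\gamma$ vanishing on $N_1$, and every such extension arises in this way. We use $(\tilde w,p)$ on $Y_\gamma$ and $(\tilde w+E,p-1)$ on $Z$. The classes in $z$ are represented by cycles in $Y^\circ$, and any choice of these cycles is allowed.

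We recall the gluing theory for this neck ([Mr], [MMR], [T], [D2]; see [KM2], [S1], [DLVW] for applications to $S^1\times S^2$). The framed flat connections on $S^1\times S^2$ form a copy of $SU(2)$. This is a nondegenerate critical manifold of the Chern–Simons function. For a manifold $N$ with this cylindrical end, the framed moduli space $\widetilde M(N)$ of energy $\kappa$ has formal dimension $8\kappa-\frac32(\chi+\sigma)(N)+3$. It has an $SO(3)$-equivariant limit map $\operatorname{hol}:\widetilde M(N)\to SU(2)$. The following statements hold, also in compact families.

(G1) As the neck length $T$ tends to infinity, any sequence of solutions on $Y^\circ\cup_TN$ has a subsequence converging to ideal solutions on $Y^\circ$, on $N$ and on copies of the cylinder. No energy is lost, and the energy on each cylinder is an integer.

(G2) Consider a compact set of regular pairs of solutions, irreducible on $Y^\circ$, at which the two limit maps are transverse. Near this set and for large $T$, the moduli space of $Y^\circ\cup_TN$ is identified with
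$$\big(\widetilde M(Y^\circ)\times_{SU(2)}\widetilde M(N)\big)/SO(3).$$
The identification is compatible with transverse cutting down over a compact part of $Y^\circ$.

The sign with which (G2) respects orientations is found by excision, as in [D1]. The orientations are defined at abelian connections with class $w$, and are extended to other $p$ by adding instantons, which commutes with gluing. At an abelian connection the determinant line is the product of a complex part, whose orientation is preserved, and a real part governed by the Mayer–Vietoris sequence. So the signs in the two formulas below depend only on $b_1$ and $b^+$.

We will change metrics near $\gamma$. Given a compact family $g_s$ on $Y$ and $\epsilon>0$, Lemma 1.1 and compactness provide a neighborhood $U$ of $\gamma$ with the following property.

(∗) For each $s$, an orthonormal basis of $\Pi(g_s)$ is represented by closed forms $\eta_i$ which vanish on $U$ and satisfy $\|\eta_i^-\|_{g_s}<\epsilon$.

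All necks are inserted inside $U$, so the forms $\eta_i$ and their estimates persist on $Y^\circ$ and on each filling. In particular the periods of $Y$ move as little as we please.

**Lemma 2.1.** *Let $B$ be a closed family of metrics on $Y$ with periods in $\Omega(Y)$. Suppose that the parametrized moduli space $M$ of $Y^\circ$, cut down by $z$, has dimension at most three. Let $\mathcal N_i$ be the framed moduli space of $N_i$ of energy $0,0,\frac14$ for $i=0,1,2$, taken over a compact family of metrics. Then $M$ is compact. For large $T$ the cut-down moduli space of $Y^\circ\cup_TN_i$ is compact, and as $T\to\infty$ its points converge to pairs in $M\times\mathcal N_i/SO(3)$ with matching limits.*

*Proof.* Consider an abelian solution on $Y^\circ$ of energy at most $-p/4$. It is asymptotically flat, so its class extends to some $\beta\in\mathcal L(Y)$. Pairing its curvature with the $\eta_i$ shows that $|\beta^+|_{g_s}=O(\epsilon)$. These norms are bounded away from zero on $\mathcal L(Y)\times B$. So for small $\epsilon$ there is no such solution, and this persists under small perturbations.

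The energy on $N_i$ is nonnegative and congruent modulo one to the stated value. Hence, in a limit as in (G1), the smooth part of the solution on $Y^\circ$ has energy $-p/4-j$ for an integer $j\ge0$, and it has at most $j$ bubble points. It is irreducible, and lies in a cut-down space of dimension at most $3-8j+4j$. Therefore $j=0$. No energy is then left for bubbles or for the cylinder, and the solution on $N_i$ has the stated energy. The same count proves the compactness assertions. ∎

For $N_0$, the solutions are flat and regular, and $\operatorname{hol}:\mathcal N_0\to SU(2)$ is a diffeomorphism. Thus $M$ is the cut-down moduli space of $Y$.

The first surgery formula goes back to Donaldson; see [S1] and [DLVW]. If $\gamma$ is primitive in $H_1(Y;\mathbb Z)/\text{torsion}$, then the inclusions of $Y^\circ$ identify the intersection forms of $Y$ and $Y_\gamma$, and $H^1(Y_\gamma)$ is the annihilator of $\gamma$.

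**Proposition 2.2.** *If $b^+(Y)=1$ and $\gamma$ is primitive modulo torsion, then $D^{\tilde w}_{Y_\gamma,\omega}(z)=\pm D^w_{Y,\omega}(\gamma z)$. When the orientations of $H^1$ are related by $\gamma$, the sign depends only on $b_1$.*

*Proof.* By (∗), the periods of the two manifolds lie in the chamber of $\omega$. The space $M$ is a closed three-manifold, and $\mathcal N_1$ is the trivial connection, which is regular. So the left side counts the points of $M$ with $\operatorname{hol}=1$. This locus is dual to $\pm\mu(\gamma)$. Indeed, on the framed space $\widetilde M$ both classes are pulled back from a generator of $H^3(SU(2))$, and $H^3(M;\mathbb Q)$ injects into $H^3(\widetilde M;\mathbb Q)$. ∎

Now let $\gamma$ have finite order $k\ge1$ in $H_1(Y;\mathbb Z)$. Let $A\subset N_2$ be the sphere $\{pt\}\times S^2$. The exact sequence of $(Y_\gamma,Y^\circ)$ shows that the intersection numbers of $A$ with integral classes form the group $k\mathbb Z$. So $A=kA_0$ modulo torsion, with $A_0$ primitive. We also have
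$$H_1(Z;\mathbb Z)=H_1(Y;\mathbb Z)/\gamma,\qquad b^+(Z)=b+1,\qquad V:=A^\perp/A=H^2(Y;\mathbb R)\oplus\mathbb RE.$$

**Proposition 2.3.** *If $(\alpha,r)$ is admissible and $\gamma$ has order $k$, then*
$$\delta_Y(\alpha,r)(z)=\varepsilon\sum_{\substack{e>0\text{ odd}\\ e^2\le4r+1}}(-1)^{(e-1)/2}\sum_{j=0}^{ke-1}\delta_Z\Big(\tilde\alpha+eE+2jA_0,\;r-\frac{e^2-1}4\Big)(z).$$
*The sign $\varepsilon$ depends only on $b_1(Y)$ and $b^+(Y)$.*

The use of a product of two reflections in the proof is taken from Ruberman [R]. A closely related family of metrics on $N_2$ occurs in the proofs of exact triangles in [KM2] and [S1].

*Proof.* The classes $E$ and $A-E$ are represented in $N_2$ by spheres of square $-1$. Composing the diffeomorphisms which reflect in them gives a diffeomorphism $R$, supported in the interior of $N_2$, such that $R^*$ fixes $\{A,E\}^\perp$ and $R^*E=E-2A$. It fixes $z$. It preserves the orientation of the moduli spaces, because $R^*$ is unipotent and changes $\tilde\alpha+E$ by twice a class of square zero.

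Choose cylindrical-end metrics $h_t$ on $N_2$, for $t\in\mathbb R$, with $h_{t+1}=R^*h_t$. By Theorem 1.2 there is a disc of metrics $g_s$, $s\in\Delta$, on $Y$ whose periods meet no wall except $W^\alpha$ and whose boundary links $W^\alpha$ once. Gluing with a long neck gives metrics $g_{s,t}$ on $Z$, parametrized by $\Delta\times\mathbb R$.

*The walls met by the family.* Suppose $\beta\in\mathcal L(Z)$ is anti-self-dual for $g_{s,t}$. Its squared $L^2$ norm is $-\beta^2\le1-p$. The class $A$ is represented by a form on the neck of norm $O(T^{-1/2})$, so $\beta\cdot A=0$ for large $T$. The image of $\beta$ in $V$ is then $\beta_Y+eE$, with $e$ odd and $\beta_Y\in\mathcal L(Y)$. Pairing with the forms in (∗) gives $|\beta_Y^+|_{g_s}=O(\epsilon)$. For small $\epsilon$ this forces $\beta_Y=\pm\alpha$ and $s\notin\partial\Delta$. So the only walls met are those of
$$\beta=\tilde\alpha+eE+2jA_0,\qquad e\text{ odd},\quad e^2\le4r+1,\quad j\in\mathbb Z,\tag{2.1}$$
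and none is met over $\partial\Delta\times\mathbb R$. These classes are admissible. For each $e$, their walls form $k|e|$ orbits under $R$.

*The intersection numbers.* Split $H=\Pi(g_{s,t})$ as $H'\oplus\mathbb RA^+$, where $H'=H\cap A^\perp$. Write $\beta^+=\psi+\phi A^+$ accordingly. The space $H'$ maps isomorphically to a maximal positive subspace of $V$. Passing from $A^\perp$ to $V$ does not increase the norms of negative parts, so (∗) shows that $H'$ is close to $\Pi(g_s)$. Hence $\psi$ is close to $\alpha^+$, and it has degree one on each $\partial\Delta\times\{t\}$.

Since $R^*$ acts trivially on $V$, the function $\psi$ is periodic in $t$, while $\phi(s,t+1)=\phi(s,t)+2e$. Therefore $\Delta\times\mathbb R$ meets $W^\beta$ in a compact set, with intersection number $\operatorname{sign}(e)$.

*Closing up the family.* Perturb the period map of $\Delta\times\mathbb R$, equivariantly and away from the boundary, to be transverse to the walls. These have codimension $b+1$, so we may also arrange that $\Delta\times\{0\}$ misses them. By Theorem 1.2 there is a family $C_0$ of metrics extending $g_{s,0}$ from $\partial\Delta$ to $\Delta$, whose period map is homotopic in $\Omega(Z)$, relative to the boundary, to the perturbed map on $\Delta\times\{0\}$.

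Apply (1.1) to the closed family made of $C_0$, $\partial\Delta\times[0,1]$ and $R^*C_0$. On $R^*C_0$ use the perturbations and representatives pulled back from $C_0$. The two ends then cancel, leaving the count $I$ over $\partial\Delta\times[0,1]$ with periodic data.

The terms of (1.1) are constant on $R$-orbits. The intersections of $\Delta\times[0,1]$ with all the walls of an orbit add up to the intersection of $\Delta\times\mathbb R$ with one of them. Each orbit of classes (2.1) thus contributes
$$\operatorname{sign}(e)\,(-1)^{(e-1)/2}\,\delta_Z(\beta)=(-1)^{(|e|-1)/2}\,\delta_Z(\beta).$$
Reflection in $E$ identifies the contributions of $e$ and $-e$. So $I$ is twice the double sum in the proposition.

*The count by gluing.* It remains to show that $I=\pm2\,\delta_Y(\alpha,r)(z)$. Apply Lemma 2.1 with $B=\partial\Delta$. The space $M$ is finite, and its signed count is $\delta_Y(\alpha,r)(z)$. The space $\mathcal N_2$, parametrized by $t\in\mathbb R/\mathbb Z$, has formal dimension $2+1=3$. It is compact because its energy is less than one.

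We have $H^1(N_2)=0$, and $N_2$ has no $L^2$ self-dual harmonic forms. So for each $t$ there is exactly one reducible of energy $\frac14$, with class $\pm E$, and it is regular as an abelian solution. Its framed orbit is a two-sphere. Normal to this orbit the deformation operator is complex linear of index zero, and such operators fail to be invertible in real codimension two. A small equivariant perturbation, periodic in $t$, therefore makes all these operators invertible and all irreducible solutions regular. The perturbation can be taken to depend only on the restriction of the connection to a compact part of $N_2$. It does not change $I$, by the compactness in Lemma 2.1.

Now $\mathcal N_2$ is the union of $S^1\times S^2$ and finitely many free orbits. By (G2),
$$I=\pm\deg(\operatorname{hol}:\mathcal N_2\to SU(2))\cdot\#M.$$
A free orbit maps into a single conjugacy class, so it has degree zero. The curvature of the reducible decays exponentially, and so represents a compactly supported class $E+y(t)A$. Equivariance gives $y(t+1)=y(t)-2$. The limiting holonomy is $\operatorname{diag}(e^{\pi iy},e^{-\pi iy})$, which goes once around the maximal torus. On $S^1\times S^2$ the map $\operatorname{hol}$ is therefore homotopic to the conjugation map $U(1)\times SU(2)/U(1)\to SU(2)$, of degree $\pm2$. ∎

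The right side of Proposition 2.3 does not involve $\Delta$. Taking $\gamma$ contractible shows that $\delta_Y(\alpha,r)$ is well defined for $b=1$ as well.

## 3: The Difference Term

Write $\tau(Y)$ for the order of the torsion subgroup of $H_1(Y;\mathbb Z)$. Our aim is to show that $\delta_Y(\alpha,r)=(-1)^{\alpha^2+1}\tau(Y)\Phi_\alpha$ for $b^+=1$ and sufficiently negative $\alpha^2$. Blowing up then gives Theorem 0.1.

### 3.1: Bordism

Consider data $(Y,E_0,\alpha,S)$, where $b^+(Y)\ge1$, $\alpha\cdot E_0=-1$ and $S\in H_2(Y;\mathbb Z)$, together with a basis $c_1,\dots,c_n$ of $H^1(Y;\mathbb Z)$. The basis orients $H^1$. Two sets of data are *matched* if they have the same values of
$$n,\quad \chi,\quad\sigma,\quad\alpha^2,\quad\alpha\cdot S,\quad S^2,\quad E_0\cdot S,\quad\langle\alpha c_ic_j\rangle,\quad\langle Sc_ic_j\rangle,\quad\langle c_ic_jc_kc_l\rangle,$$
where $\langle\cdot\rangle$ denotes integration over the manifold. Let $z$ be a monomial in $x$, $S$ and the dual basis of $H_1(Y;\mathbb Q)$.

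**Proposition 3.1.1.** *For admissible $(\alpha,r)$, the number $\delta_Y(\alpha,r)(z)/\tau(Y)$ is the same for matched data.*

*Proof.* Let the data on $Y$ and $Y'$ be matched, and apply Proposition 2.3 to a circle of finite order in each. A term on $Z$ and a term on $Z'$ with the same $e$ again have matched data, whatever the values of $j$. This holds because $A$ is orthogonal to all the classes involved, including the products $c_ic_j$. The signs $\varepsilon$ also agree.

First suppose that $\tau(Y)=\tau(Y')=1$, and argue by induction on $r$. Write $Y=Y_0\#\overline{\mathbb{CP}}^2$ using $E_0$, and similarly for $Y'$. The $c_i$ and the components of $\alpha$ and $S$ give maps from $Y_0$ and $Y_0'$ to
$$\mathcal K=T^n\times\mathbb{CP}^\infty\times\mathbb{CP}^\infty.$$
The oriented bordism group $\Omega_4(\mathcal K)=\mathbb Z\oplus H_4(\mathcal K;\mathbb Z)$ is torsion free, and is detected by the numbers listed above. So there is a connected bordism $W\to\mathcal K$ between the two maps.

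We simplify $W$ by trading handles, as in [W] and [Kre]. Take a handle decomposition without $0$- or $5$-handles. For each $1$-handle choose a circle passing once over it and over no other $1$-handle. Since $\pi_1(Y_0)$ maps onto $\pi_1(\mathcal K)$, the circle can be chosen null-homotopic in $\mathcal K$. Surgery on it in the interior of $W$ replaces the $1$-handle by a $3$-handle, and the map to $\mathcal K$ extends. Working from the other end replaces the $4$-handles by $2$-handles.

The level between the $2$- and $3$-handles is now obtained from each of $Y_0$ and $Y_0'$ by surgery on circles which are null-homotopic in $\mathcal K$, and hence null-homologous. The numbers of circles are equal, because the Euler characteristics agree.

Perform these surgeries one at a time, blowing up after each. At each stage take $\tilde\alpha$ and the lift of $S$ from the classes on $W$, and add the new exceptional class to $\alpha$. This gives two chains of data of the same length, matched at each stage, whose last members are diffeomorphic by a map identifying the data.

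At each stage $k=1$. The terms with $e\ge3$ in Proposition 2.3 have smaller $r$, so they agree in the two chains by induction. There is only one term with $e=1$, and it is the difference term of the next stage. So the discrepancy between the two chains is unchanged, up to sign, from one stage to the next. It vanishes at the last stage, and hence at the first.

For the general case, use induction on $\tau(Y)+\tau(Y')$. Choose circles of finite orders $k$ and $k'$, not both equal to one. Then $\tau(Y)=k\tau(Z)$ and $\tau(Y')=k'\tau(Z')$. By induction, all the numbers $\delta_Z/\tau(Z)$ and $\delta_{Z'}/\tau(Z')$ occurring for a given $e$ have a common value. There are $ke$ of them on one side and $k'e$ on the other, so Proposition 2.3 gives the result. ∎

### 3.2: Ruled Surfaces

Let $P$ be a smooth projective surface with canonical class $K$, and let $\mathfrak A$ be a supercommutative $\mathbb Q$-algebra. Take even elements $\xi\in H^{\le2}(P)\otimes\mathfrak A$ and $\zeta\in H^{\ge2}(P)\otimes\mathfrak A$. On $P\times P^{[l_1]}\times P^{[l_2]}$, let $\mathcal Z_1,\mathcal Z_2$ be the universal subschemes, $I_1,I_2$ their ideal sheaves, and $\pi$ the projection along $P$. Put
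$$v_k=-\pi_*\big[\operatorname{ch}(I_2)^\vee\operatorname{ch}(I_1)\,e^\xi(1+e^K)\operatorname{td}(P)\big]_{k+2}.$$
The subscript is complex degree, with $\xi$ counted as having degree one. Define a formal series
$$G(t)=\sum_{l_1,l_2}(-1)^{l_1+l_2}\int_{P^{[l_1]}\times P^{[l_2]}}t^{-v_0}\exp\Big(\sum_{k\ge1}\frac{(k-1)!\,v_k}{t^k}+\pi_*\big(\zeta\,([\mathcal Z_1]+[\mathcal Z_2]-\tfrac14(t-\xi)^2)\big)\Big).$$
Here $v_0=2(l_1+l_2)-\langle\xi^2\rangle-2\chi(\mathcal O_P)$, and $G$ is expanded in $\zeta$ and $t^{-1}$.

We quote two results. In both, $P$ has $p_g=0$, irregularity $g$, and $-K$ effective. The wall of $\alpha$ meets the ample cone, and is defined only by $\pm\alpha$ in the degree considered. We take $w=\alpha$ and the complex homology orientation.

(M) (Muñoz [Mu, §2]; for $g=0$ see [FQ], [EG].) Let $\xi=\alpha+2\mathcal E$, and let $\zeta$ be dual to $yx+S+\gamma$, where $\gamma$ is a sum of one-cycles with odd indeterminate coefficients. The jump across the wall, evaluated on $\exp(yx+S+\gamma)$, is
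$$(-1)^{\alpha^2+1+g}\operatorname*{Coeff}_{t^{-1}}\int_JG(t).$$

Muñoz states this in terms of the Segre classes of
$$\mathcal Ext^1_\pi(I_2,I_1(\xi))\oplus\mathcal Ext^1_\pi(I_1,I_2(-\xi))^\vee.$$
By Serre duality and Riemann–Roch, this bundle has $\operatorname{ch}_k=v_k$. If its Chern roots are $\lambda_i$, the factor of $G$ involving the $v_k$ is $\prod(t-\lambda_i)^{-1}$, which generates those Segre classes.

(GNY) If $P$ is rational, the jump is $(-1)^{\alpha^2+1}\Phi_\alpha$. This is Göttsche's formula [G], proved for such walls in [GNY].

To pass from rational surfaces to irregular ones we use the following lemma. A dot denotes $d/dt$.

**Lemma 3.2.1.** *There are series $a_m(t)$, indexed by the monomials $m$ in $\xi,\zeta,K,c_2$ and independent of $P,\mathfrak A,\xi,\zeta$, such that $\log G=\sum_ma_m(t)\langle m\rangle$. They satisfy*
$$3a_{\xi^3}=-\dot a_{\xi^2},\qquad a_{\zeta\xi}=-\dot a_\zeta,\qquad2a_{\zeta\xi^2}=-\dot a_{\zeta\xi},\qquad2a_{K\xi^2}=-\dot a_{K\xi}.\tag{3.2.1}$$

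*Proof.* Let $G_0$ be the term with $l_1=l_2=0$. Its logarithm has the stated form by inspection.

Each coefficient of $G/G_0$ is a finite sum of integrals over spaces $P^{[l_1]}\times P^{[l_2]}\times P^j$. The integrands are polynomials in the Chern classes of the universal ideal sheaves, multiplied by monomials in $\xi,\zeta,K,c_2$ pulled back from the factors of $P^j$. The induction of [EGL, §3], applied to two Hilbert schemes as in [GNY, §5], replaces $P^{[l]}\times P^j$ by $P^{[l-1]}\times P^{j+1}$. It proceeds by pull-back and the projection formula, so it carries along any class pulled back from $P^j$.

The induction ends with an integral over a power of $P$, of a universal polynomial in those pulled-back classes, the Chern classes of $P$ and the diagonals. Hence each coefficient of $\log(G/G_0)$ is a universal polynomial in the $\langle m\rangle$.

This applies to disconnected surfaces, and $G$ is multiplicative under disjoint union. Taking $N$ copies of $(P,\xi,\zeta)$ multiplies both $\log G$ and every $\langle m\rangle$ by $N$. Since this holds for all $N$, only the linear part of the universal polynomial contributes.

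Now let $P$ be rational, $\xi=\alpha$ and $\zeta=yx+S$. Replace $\xi$ by $\xi+\epsilon$, with $\epsilon^2=0$. Then $v_k$ becomes $v_k+\epsilon v_{k-1}$, where $v_{-1}=0$, so $G(t)$ becomes $G(t-\epsilon)$. Comparing the coefficients of $\epsilon\alpha^2$, $\epsilon y$, $\epsilon\,\alpha\cdot S$ and $\epsilon\,K\cdot\alpha$ in the logarithms gives (3.2.1). ∎

**Proposition 3.2.2.** *Let $P$ be a blown-up ruled surface satisfying the hypotheses of (M). Then the jump across the wall of $\alpha$ is $(-1)^{\alpha^2+1+g}\Phi_\alpha$, where $J$ is oriented as in (M).*

*Proof.* On a rational surface,
$$\log G=a_{\xi^2}\alpha^2+a_{K\xi}K\cdot\alpha+a_{K^2}K^2+a_{c_2}c_2+a_\zeta y+a_{\zeta\xi}\alpha\cdot S+a_{K\zeta}K\cdot S+a_{\zeta^2}S^2.$$
By degree considerations, the terms with $l_1+l_2=l$ are of order $t^{-4l}$ relative to those with $l=0$. In particular $a_\zeta\in-\frac14t^2(1+t^{-4}\mathbb Q[[t^{-4}]])$. So the equation $a_\zeta(t)=-u(q)$ has a unique solution $t\in q^{-1/4}(1+q\mathbb Q[[q]])$. Under this substitution,
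$$\operatorname*{Coeff}_{t^{-1}}G=\operatorname*{Coeff}_{q^0}(-4t'G).$$

We compare $-4t'G$ with the bracket in (0.1). Both depend on $y$ through the factor $e^{-yu}$. Fix $r\geq 0$ and $j\le2$. Take a primitive wall class with $-\alpha^2>r$ and $-\alpha^2-3-j=2k\ge0$. At $y=0$, the part of degree $j$ in $S$ of either expression is $q^{k/2}$ times a power series in $q$. By (M) and (GNY), the two parts have the same constant term after multiplication by $u^{k+2i}$, for $0\le i\le r$. Since $u^{k+2i}$ is $q^{-k/2-i}$ times a unit, the two power series agree modulo $q^{r+1}$.

There are enough such walls. Take $\mathbb P^1\times\mathbb P^1$, with rulings $C$ and $F$, blown up once or twice, and $\alpha=C-aF+eE_1$ with $a$ large. For $e=1,3$, the vectors $(\alpha^2,K\cdot\alpha,K^2)$ affinely span $\mathbb Q^3$, and $e=0$ supplies even $\alpha^2$. Use $j=0,1,2$ in turn, taking logarithms when $j=0$, and let $r\to\infty$. We obtain
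$$a_{\xi^2}=-\tfrac14\log q,\qquad a_{K\xi}=a_{K\zeta}=0,\qquad a_{\zeta\xi}=\frac1{2f},\qquad a_{\zeta^2}=\frac{\theta'}{2\theta f^2},$$
and, when $K^2+c_2=12$,
$$-4t'\exp(a_{K^2}K^2+a_{c_2}c_2)=\theta^{\sigma+8}f^{-3}.$$

The classical identities $(\log(\theta_2/\theta_3))'=\theta^4/4$ and $\theta_3^4-\theta_2^4=\theta^4$ give $u'=-\theta^8/(8f^2)$. The second equation of (3.2.1) then shows that $-4t'=\theta^8/f$. The expression $a_{K^2}K^2+a_{c_2}c_2$ is linear in $\sigma$ and $\chi(\mathcal O_P)$, so for every surface
$$\exp(a_{K^2}K^2+a_{c_2}c_2)=\theta^\sigma f^{-2\chi(\mathcal O_P)}.$$
The other equations of (3.2.1) give
$$a_{\xi^3}=-\frac f{3\theta^8},\qquad a_{\zeta\xi^2}=-\frac{f'}{f\theta^8},\qquad a_{K\xi^2}=0.$$

Now take $P$, $\xi$ and $\zeta$ as in (M), so that $\chi(\mathcal O_P)=1-b_1/2$. We have $\langle\xi^2\rangle=\alpha^2$, $\langle\zeta\rangle=y$, $\langle\zeta^2\rangle=S^2$, and
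$$\langle\xi^3\rangle=12\nu(\alpha),\qquad\langle\zeta\xi\rangle=\alpha\cdot S+2\nu(\gamma),\qquad\langle\zeta\xi^2\rangle=4\nu(S).$$
Also $\langle\xi^4\rangle=16\langle\mathcal E^4\rangle=0$, because $H^1(P)$ comes from the base curve. Every monomial whose coefficient we have not computed, other than $\xi^4$, has integral zero for reasons of degree. Substituting in Lemma 3.2.1 turns $\int_J(-4t'G)$ into the bracket of (0.1). ∎

### 3.3: The Models

Let $b^+(Y)=1$ and $n=b_1(Y)$. Fourfold products in $H^1(Y;\mathbb R)$ vanish, since otherwise the twofold products would span a subspace of signature $(3,3)$. The twofold products therefore span an isotropic subspace, of dimension at most one (compare [Mu, §2]). Modulo torsion we may write
$$c\cup c'=\lambda(c,c')\,\Sigma,$$
where $\lambda$ is an integral alternating form and $\Sigma$ is a primitive class of square zero. If all products vanish we put $\lambda=0$ and $\Sigma=0$. Note that $\Sigma\cdot E_0=0$.

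**Proposition 3.3.1.** *Suppose that $b^+(Y)=1$, $b^-(Y)\ge6$ and $(\alpha,r)$ is admissible. Put $m=\alpha\cdot\Sigma$, and suppose $-\alpha^2\ge2nm^2+2|m|+2$. Then*
$$\delta_Y(\alpha,r)=(-1)^{\alpha^2+1}\tau(Y)\,\Phi_\alpha.$$

*Proof.* Over a curve $\Gamma$ of genus $n$, take the ruled surface $\mathbb P(\mathcal O\oplus K_\Gamma(2\,pt))$. It has a section $C_0$ of square $-2n$. If $F$ is the fibre, $-K=2C_0+2F$ is effective. Put $C=C_0+nF$. Then $C^2=0$, $C\cdot F=1$, and $C+sF$ is ample for $s>n$.

Blow up $b^-(Y)-1$ distinct points of $C_0$ to get a surface $P$, with exceptional classes $E_0',E_1',\dots$. The class $-K$ remains effective. We choose
$$\alpha'=mC-aF+E_0'+\sum_{i=1}^4e_iE_i'$$
with $\alpha'^2=\alpha^2$, as follows.

If $m\ne0$, write $-\alpha^2-1=2ma+\sum e_i^2$ with $0\le\sum e_i^2<2|m|$, using the four squares theorem. The hypothesis gives $a/m>n$. So $\alpha'$ is orthogonal to an ample class $C+sF-\sum\epsilon_iE_i'$, with $s$ near $a/m$ and the $\epsilon_i>0$ small.

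If $m=0$, take $a=0$ and $e_i\le0$ with $\sum e_i^2=-\alpha^2-1>0$. Then $\alpha'$ is orthogonal to such an ample class whenever $\epsilon_0=-\sum e_i\epsilon_i$.

In both cases Proposition 3.2.2 computes $\delta_P(\alpha',r)$.

The cup product on $H^1(P;\mathbb Z)=\mathbb Z^n\oplus\mathbb Z^n$ is the standard symplectic form times $F$. Write $\lambda=L-L^T$ for an integer matrix $L$. The graph of $L$ is a direct summand on which the symplectic form restricts to $\lambda$. Choose disjoint circles $\gamma_1,\dots,\gamma_n$ in $P$ representing a basis of its annihilator, and let $Y'$ be the result of surgery on them.

The manifold $Y'$ has the intersection form of $P$, and $\tau(Y')=1$. Its first cohomology is the graph of $L$, with cup product $\lambda F$. By Proposition 2.2,
$$\delta_{Y'}(\alpha',r)(z)=\pm\delta_P(\alpha',r)(\gamma_1\cdots\gamma_nz).$$
The class $\nu(\gamma_1)\cdots\nu(\gamma_n)$ is dual to the subtorus $J(Y')\subset J(P)$, and the exponent $b_1-3-k$ in (0.1) is the same on the two sides. So the proposition holds for $Y'$. All the signs introduced depend only on $n$, and we absorb them in the orientation of $J$.

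It remains to compare $Y$ with $Y'$. Their intersection forms are odd and indefinite, of the same rank and signature, and hence isomorphic. The triples $(\alpha,\Sigma,E_0)$ and $(\alpha',F,E_0')$ have the same Gram matrix. Each triple is linearly independent, since $\alpha^2<-1$. (If $\lambda=0$, omit $\Sigma$ and $F$.) By Witt's theorem, a rational isometry takes one triple to the other.

Given $S\in H_2(Y;\mathbb Q)$, let $S'$ be its image under this isometry, and scale so that both are integral. The data on $Y$ and $Y'$ are then matched. Formula (0.1) takes the same value on matched data, so Proposition 3.1.1 and polarization in $S$ finish the proof. ∎

### 3.4: The General Case

*Proof of Theorem 0.1.* By Section 1, the invariants of $X\#\overline{\mathbb{CP}}^2$ for $w+E$ depend only on the chamber. A point $\omega$ in a chamber of $X$ can lie on only one wall of the blow-up, namely $E^\perp$. Reflection in $E$ exchanges the two sides of this wall. It changes the sign of $Ez$, and it also changes the orientation, since it replaces $w+E$ by $w-E$. So the two sides give the same value. This proves the first assertion, and shows that
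$$D^w_{X,\omega}(z)=D^{w+E}_{X\#\overline{\mathbb{CP}}^2,\;\omega-\epsilon E}(Ez)$$
for small $\epsilon>0$.

The elementary blow-up formula states that the same identity holds for each further blow-up ([Ko], [MM], [G, §2]). Put $Y=X\#k\overline{\mathbb{CP}}^2$ and $\hat\omega_\pm=\omega_\pm-\sum\epsilon_iE_i$, where $1\gg\epsilon_1\gg\dots\gg\epsilon_k>0$. Then
$$D^w_{X,\omega_\pm}(z)=D^{w+\sum E_i}_{Y,\hat\omega_\pm}(E_1\cdots E_kz),$$
and the Pontryagin number on $Y$ is $p-k$.

The walls separating $\hat\omega_-$ from $\hat\omega_+$ are those of the classes
$$\beta=\alpha+\sum e_iE_i,\qquad e_i\text{ odd},\quad\beta^2\ge p-k,$$
where $\alpha\in w+2H^2(X;\mathbb Z)$ satisfies $\alpha\cdot\omega_-<0<\alpha\cdot\omega_+$ and $\alpha^2\ge p$. Classes $\alpha$ which are torsion do not occur, because we use the same $\epsilon_i$ at both ends.

There are finitely many such $\alpha$, and they do not depend on $k$. For each $\beta$ we have $-\beta^2>k$, while the number of singular points is at most $|p|/4$, and $\sum(e_i^2-1)\le|p|$. So for large $k$ some $e_i$ equals $\pm1$, and $\beta$ is admissible. Since $\beta\cdot\Sigma=\alpha\cdot\Sigma$, Proposition 3.3.1 applies to every $\beta$ once $k$ is large.

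Formula (1.1) now gives the wall-crossing formula of the theorem for $Y$ and $\hat\omega_\pm$. The factor $\tau(Y)$ is the number of integral classes $\ell$ with a given real image.

It remains to sum over the $e_i$, which we do one index at a time. Replace $(w,\alpha,z)$ by $(w+E,\alpha+eE,Ez)$. The sign $(-1)^{\ell^2+\alpha^2+1}$ is multiplied by $-(-1)^{(e-1)/2}$. The bracket in (0.1) is multiplied by $-e\,q^{e^2/4}/(2f\theta)$. By Jacobi's identity,
$$\sum_{e\text{ odd}}(-1)^{(e-1)/2}\,\frac e2\,q^{e^2/4}=\tfrac12\theta_2\theta_3\theta=f\theta.$$
So each sum contributes a factor of one, and we are left with the stated formula for $X$. ∎

**Remark:** Let $b_1=0$ and $z=S^{d-2l}x^l$, and put $c=\sigma+8$. The coefficient of $(\alpha\cdot S/2)^{d-2l}$ in $(-1)^r(-4)^l\Phi_\alpha(z)$ is
$$2d+2c+6-24l\qquad\text{for }r=1,$$
$$2d^2+4dc+2c^2+13d+10c+21+l(288l-48d-48c-408)\qquad\text{for }r=2.$$
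These are the corresponding coefficients in [L, Propositions 2.1 and 3.0], where $c$ is written $p_+$.

## References

[C] B. Chen, *A smooth compactification of the moduli space of instantons and its application*, arXiv:math/0204287.

[DLVW] A. Daemi, T. Lidman, D. S. Vela-Vick, C.-M. M. Wong, *Ribbon homology cobordisms*, Adv. Math. 408 (2022).

[D1] S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

[D2] S. K. Donaldson, *Floer Homology Groups in Yang–Mills Theory*, Cambridge, 2002.

[DK] S. K. Donaldson, P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[EG] G. Ellingsrud, L. Göttsche, *Variation of moduli spaces and Donaldson invariants under change of polarization*, J. Reine Angew. Math. 467 (1995).

[EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).

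[FL] P. M. N. Feehan, T. G. Leness, *An SO(3)-monopole cobordism formula relating Donaldson and Seiberg–Witten invariants*, Mem. Amer. Math. Soc. 256 (2018), no. 1226.

[FQ] R. Friedman, Z. Qin, *Flips of moduli spaces and transition formulas for Donaldson polynomial invariants of rational surfaces*, Comm. Anal. Geom. 3 (1995).

[G] L. Göttsche, *Modular forms and Donaldson invariants for 4-manifolds with $b_+=1$*, J. Amer. Math. Soc. 9 (1996).

[GNY] L. Göttsche, H. Nakajima, K. Yoshioka, *Instanton counting and Donaldson invariants*, J. Differential Geom. 80 (2008).

[Ko] D. Kotschick, *SO(3)-invariants for 4-manifolds with $b_2^+=1$*, Proc. London Math. Soc. 63 (1991).

[KoM] D. Kotschick, J. W. Morgan, *SO(3)-invariants for 4-manifolds with $b_2^+=1$, II*, J. Differential Geom. 39 (1994).

[Kre] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Kr] P. B. Kronheimer, *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70 (2005).

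[KM1] P. B. Kronheimer, T. S. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. 41 (1995).

[KM2] P. B. Kronheimer, T. S. Mrowka, *Khovanov homology is an unknot-detector*, Publ. Math. IHÉS 113 (2011).

[L] T. G. Leness, *Donaldson wall-crossing formulas via topology*, arXiv:dg-ga/9603016.

[MaM] M. Mariño, G. Moore, *Donaldson invariants for non-simply connected manifolds*, arXiv:hep-th/9804104.

[Mc] M. C. McCord, *Singular homology groups and homotopy groups of finite topological spaces*, Duke Math. J. 33 (1966).

[Moc] T. Mochizuki, *Donaldson Type Invariants for Algebraic Surfaces*, Lecture Notes in Math. 1972, Springer, 2009.

[MW] G. Moore, E. Witten, *Integration over the u-plane in Donaldson theory*, arXiv:hep-th/9709193.

[MM] J. W. Morgan, T. S. Mrowka, *A note on Donaldson's polynomial invariants*, Int. Math. Res. Not. (1992), no. 10.

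[MMR] J. W. Morgan, T. S. Mrowka, D. Ruberman, *The $L^2$-Moduli Space and a Vanishing Theorem for Donaldson Polynomial Invariants*, International Press, 1994.

[Mr] T. S. Mrowka, *A local Mayer–Vietoris principle for Yang–Mills moduli spaces*, thesis, Berkeley, 1988.

[Mu] V. Muñoz, *Wall-crossing formulae for algebraic surfaces with $q>0$*, arXiv:alg-geom/9709002.

[R] D. Ruberman, *An obstruction to smooth isotopy in dimension 4*, Math. Res. Lett. 5 (1998).

[S1] C. Scaduto, *Instantons and odd Khovanov homology*, J. Topol. 8 (2015).

[S2] C. Scaduto, *Metric stretching and the period map for smooth 4-manifolds*, arXiv:2309.16820.

[T] C. H. Taubes, *$L^2$ Moduli Spaces on 4-Manifolds with Cylindrical Ends*, International Press, 1993.

[W] C. T. C. Wall, *On simply-connected 4-manifolds*, J. London Math. Soc. 39 (1964).
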